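\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\setlist[enumerate]{label=\textup{(\alph*)}}

\newcommand{\e}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\alg}{\mathcal{A}}
\newcommand{\hHi}{\widehat{\mathcal{H}}}
\newcommand{\halg}{\widehat{\mathcal{A}}}
\newcommand{\Lm}{\mathsf{L}}
\newcommand{\Rm}{\mathsf{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cexp}{\mathbb{E}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\ket}[1]{\lvert#1\rangle}
\newcommand{\bra}[1]{\langle#1\rvert}
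\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{informal}{Main Result (informal)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{From decay of correlations\\ to automorphic equivalence of Gibbs states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a positive-temperature counterpart of quasi-adiabatic continuation, in which decay of correlations takes the place of the spectral gap.
If the Gibbs states along a smooth path of finite-range quantum spin Hamiltonians have exponentially decaying correlations, then their canonical purifications are transported exactly, in unit time, by a Hamiltonian with exponentially decaying interactions.
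Conversely, such a transport preserves decay of correlations.
The bounds are independent of the volume, and there is no restriction on dimension, temperature or commutativity.
We also show that uniform decay of correlations is equivalent to exact preparation from a product state in unit time, and we construct local Lindblad evolutions that follow the Gibbs states themselves.

As applications, the purified plus state of the Ising model is generated exactly from a product state at every non-critical temperature, whereas no path of classical or quantum Hamiltonians with decay of correlations leads from the low-temperature $\Z_2$ gauge theory in three dimensions to infinite temperature.
\end{abstract}

\tableofcontents

\section{Introduction}

At zero temperature, two ways of saying that quantum lattice systems are in the same phase are linked by a theorem.
If a path of local Hamiltonians keeps its spectral gap open, then its ground states are mapped to one another by a local time evolution of bounded duration.
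This is quasi-adiabatic continuation~\cite{HW}, or automorphic equivalence~\cite{BMNS}, and the classification of gapped phases rests on it.
The present paper establishes the corresponding link at positive temperature.

We begin with an informal account of the objects involved.
Take a finite set $\Lambda\subset\Z^\nu$ and a finite-range Hamiltonian $H$, into which we absorb the inverse temperature.
Its Gibbs state and the \emph{canonical purification}, or thermofield double, of that state are
\[
\rho=\e^{-H}/\Tr \e^{-H}
\qquad\text{and}\qquad
\Omega=\rho^{1/2}.
\]
Here $\Omega$ is regarded as a pure state of a lattice system with two spins per site.
The usual sign that $\rho$ is away from a phase transition is \emph{decay of correlations}: the covariance of two observables is exponentially small in the distance between their supports.
The decay is called \emph{uniform} if it also holds for the restrictions of $H$ to all subsets of $\Lambda$.
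Finally, a \emph{local flow} is the unit-time evolution under a time-dependent Hamiltonian with exponentially decaying interactions, whose strength does not depend on $\Lambda$.

Capel, Moscolari, Teufel and Wessel~\cite{CMTW} proved that decay of correlations makes a Gibbs state stable against local perturbations, and that its uniform version is equivalent to local indistinguishability.
Their tool is Hastings' quantum belief propagation~\cite{QBP}, and they point out both its resemblance to the spectral flow of gapped ground states and the main difference: it is neither unitary nor trace preserving.
Its norm can grow exponentially with the size of the perturbation, so it does not give a locality preserving map when the Hamiltonian is changed everywhere.
Whether such a map exists is the basic question in the classification of thermal phases by local transformations~\cite{Hastings11,SM,CPG}.

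Several partial answers are known.
Brand\~ao and Kastoryano~\cite{BK} prepared Gibbs states approximately, by channels of logarithmic range, assuming uniform decay of correlations and a Markov property; see also~\cite{CR}.
Ma, Khemani and Sang~\cite{MKS} connected the Gibbs states along a path approximately, by circuits of polylogarithmic range.
For non-commuting Hamiltonians they assume decay of correlations for all small extensive perturbations of the path, and they leave open whether decay on the path itself is enough.
Locally reversible circuits of this kind lift to approximate unitary circuits on the purifications~\cite{HSWZ}.
Approximate preparation of the purification from a correlation bound is studied in~\cite{HS}, and there are results specific to high temperature~\cite{KYL} and to one dimension~\cite{PSBM}.

The work closest to ours is that of Yin and Khemani~\cite{YK}.
They construct exact flows, and also exact Lindblad evolutions, for \emph{commuting} Hamiltonians with \emph{strong} decay of correlations.
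This condition allows fast power laws, but it requires that conditioning on any distant configuration, however unlikely, has little effect.
It fails, for instance, in the plus phase of the Ising model.

We obtain the exact flow for general finite-range Hamiltonians from ordinary decay of correlations, and this hypothesis turns out to be necessary.

\begin{informal}
Consider finite-range quantum spin Hamiltonians in any dimension and at any positive temperature.
\begin{enumerate}
\item Let $\rho(s)$ be the Gibbs states along a smooth path, and let $\rho(0)$ have decay of correlations.
Then all $\rho(s)$ have decay of correlations if and only if $\Omega(s)=U(s)\,\Omega(0)$ for a local flow $U$ (Theorem~\ref{thm:flow}).
\item An interaction has uniform decay of correlations if and only if the purified Gibbs states of all its restrictions are generated from a product state by local flows, with one auxiliary qubit per site (Theorem~\ref{thm:trivial}).
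\item Along a path with decay of correlations, the Gibbs states are connected in both directions by unit-time Lindblad evolutions of range $\ell$, up to an error $C\abs{\Lambda}\e^{-c\ell}$ (Theorem~\ref{thm:lindblad}).
\end{enumerate}
\end{informal}

Statement~(b) needs no path.
It shows that the equivalent locality properties of~\cite{CMTW} characterize the interactions all of whose restrictions are in the trivial phase.
Statement~(c) answers the question of~\cite{MKS}.
Under our hypothesis its error term cannot be removed (Remark~\ref{rem:noexact}), which is why the exact statements concern purifications.

The proof has two steps.
First we show that $\Omega$ inherits decay of correlations from $\rho$, with a prefactor polynomial in the size of the regions.
Li, Firanko and Hsieh~\cite{LFH} proved an implication of this type for approximately Markov states, with a focus on regions of bounded size.
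To get a polynomial prefactor from covariance bounds alone, we use the global Markov property of Gibbs states, recently proved by Nishikawa and Kuwahara~\cite{NK}.

The second step concerns arbitrary pure states with decay of correlations.
We show that for every localized operator $A$ there is an exponentially localized \emph{self-adjoint} $K$ with
\[
K\,\Omega=(A-\av{A})\,\Omega .
\]
Applied to the generator of quantum belief propagation, this turns a non-unitary flow into a unitary one.
An approximate version of this replacement underlies the imaginary time algorithm of Motta et al.~\cite{Motta}.
Exact statements of this kind are known for gapped ground states, where they come from filter functions~\cite{BMNS,KS}.
We have no gap, and instead correct the error at larger and larger length scales, in the manner of Kadison's transitivity theorem~\cite{Kadison}.

We treat finite-range Hamiltonians and exponential decay only.
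We do not claim that the generators can be computed efficiently, nor that a flow between two purifications comes from a path of Hamiltonians.

\subsection{Organization of the paper}

Section~\ref{sec:setup} fixes the definitions, and Section~\ref{sec:applications} presents applications, whose proofs are in Appendix~\ref{app}.
Section~\ref{sec:tools} collects the known results that the general theory uses.
The two steps described above occupy Sections~\ref{sec:purification} and~\ref{sec:generators}.
The three main theorems are proved in Sections~\ref{sec:flow}, \ref{sec:trivial} and~\ref{sec:lindblad}.

\section{Mathematical setup and main concepts}\label{sec:setup}

Let $\Lambda\subset\Z^\nu$ be finite and let $d$ be the $\ell^1$-distance.
For $X\subset\Lambda$ and real $r\ge0$ put
\[
X_r:=\{y\in\Lambda: d(y,X)\le r\},\qquad B_r(x):=\{x\}_r ,
\]
so that $\abs{X_r}\le\abs{X}(2r+1)^\nu$.
Each site carries the space $\mathbb{C}^D$.
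We write $\Hi_X$ for the Hilbert space of $X$ and $\alg_X\subset\alg_\Lambda$ for its operators, with $\Hi_\emptyset=\mathbb{C}$.
The norms $\norm{\cdot}$, $\norm{\cdot}_1$ and $\norm{\cdot}_2$ of an operator are the operator, trace and Hilbert--Schmidt norms.
A subscript on a density matrix denotes a marginal, and $\av{\cdot}$ denotes an expectation value.

Fix $R\ge1$ and $J>0$.
A \emph{finite-range interaction} is a family of self-adjoint $\Psi(Z)\in\alg_Z$, $Z\subset\Lambda$, such that
\[
\Psi(Z)=0\ \text{ if }\diam Z>R,
\qquad
\sup_{z\in\Lambda}\sum_{Z\ni z}\norm{\Psi(Z)}\le J .
\]
Translation invariance is not required, so boundary conditions can be included in $\Psi$.
For $S\subset\Lambda$ let
\[
H_S:=\sum_{Z\subset S}\Psi(Z),\qquad
\rho^S:=\e^{-H_S}/\Tr\e^{-H_S}.
\]
We regard $\rho^S$ as a state on all of $\Lambda$, maximally mixed outside $S$, and we write $H=H_\Lambda$ and $\rho=\rho^\Lambda$.
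A \emph{smooth path} is a $C^1$ map $[0,1]\ni s\mapsto\Psi(s)$ such that all $\Psi(s)$ and all derivatives $\dot\Psi(s)$ are finite-range interactions.
Since the temperature is absorbed in $\Psi$, it may vary along a path.

The content of all results lies in their uniformity.
The letters $C,c>0$ denote constants that may change from line to line.
\emph{These constants, and all constants in the conclusion of a statement, depend only on $\nu,D,R,J$ and on the constants in its hypotheses.
They never depend on $\Lambda$.}
An equivalence is understood in this sense in each direction.

\subsection{Decay of correlations}

For a state $\omega$, given as a density matrix or a unit vector, and disjoint $X,Y\subset\Lambda$, let $\Cov_\omega(X;Y)$ be the supremum of $\abs{\av{AB}_\omega-\av{A}_\omega\av{B}_\omega}$ over operators $A$ and $B$ of norm at most one supported in $X$ and $Y$.
The following is the exponential case of the definition in~\cite{CMTW}, with polynomial prefactors.

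\begin{definition}[Decay of correlations]\label{def:DC}
A state $\omega$ has \emph{decay of correlations}, with constants $C,c>0$ and $n\ge0$, if
\[
\Cov_\omega(X;Y)\le C\,(\abs{X}\abs{Y})^n\,\e^{-c\,d(X,Y)}
\]
for all disjoint non-empty $X,Y\subset\Lambda$.
A smooth path has decay of correlations if its Gibbs states $\rho(s)$ do, with common constants.
An interaction has \emph{uniform decay of correlations} if the states $\rho^S$, $S\subset\Lambda$, have decay of correlations with common constants.
\end{definition}

\subsection{Canonical purification}

Let $\hHi_X$ be the space $\alg_X$ with the scalar product $\av{\psi,\psi'}=\Tr(\psi^*\psi')$, the trace being over $\Hi_X$.
Then $\hHi_\Lambda=\bigotimes_x\hHi_{\{x\}}$ is again a lattice system, which we call the \emph{doubled system}.
The algebra $\halg_X$ of operators on $\hHi_X$ is spanned by the products $\Lm(A)\Rm(B)$ with $A,B\in\alg_X$, where $\Lm(A)\psi=A\psi$ and $\Rm(B)\psi=\psi B$.
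A unit vector $\psi\in\hHi_\Lambda$ purifies the state $\psi\psi^*$, in the sense that $\av{\Lm(A)}_\psi=\Tr(\psi\psi^*A)$.
The canonical purifications of $\rho$, $\rho^S$ and $\rho(s)$ are their square roots $\Omega$, $\Omega^S$ and $\Omega(s)$.
For $H=0$ one obtains $\Omega^\emptyset$, a product over the sites of maximally entangled pairs.

\subsection{Local flows}

The next definition applies to the doubled system and to any other lattice system on $\Lambda$ with finite-dimensional sites.

\begin{definition}[Local flow]\label{def:flow}
An operator $A$ is \emph{localized at $x$}, with constants $C,c$, if $\norm{A}\le C$ and for every $r\ge0$ there is an operator $A^{(r)}$ supported in $B_r(x)$ with
\[
\norm{A-A^{(r)}}\le C\e^{-cr}.
\]
A \emph{local generator} is a sum $K=\sum_{x\in\Lambda}K_x$ of self-adjoint operators $K_x$ localized at $x$, with common constants.
A \emph{local flow} is the solution of
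\[
\I\,\dot U(s)=K(s)\,U(s),\qquad U(0)=\unit,\qquad s\in[0,1],
\]
where the $K(s)$ are local generators with common constants and each $K_x(s)$ is piecewise continuous in $s$.
\end{definition}

\section{Applications of the general results}\label{sec:applications}

Any bound on correlations can be fed into the main theorems.
We give three examples before turning to the general theory.

\subsection{Quantum spin systems at high temperature}

For $J$ below a threshold depending on $\nu$ and $R$, all finite-range interactions have decay of correlations with common constants; see~\cite{KGK} and~\cite[Section~3.4]{CMTW}.
Theorem~\ref{thm:flow}, applied to the path $s\mapsto s\Psi$, gives the following.

\begin{corollary}
For $J$ small enough, the purified Gibbs state of every finite-range interaction equals $U(1)\,\Omega^\emptyset$ for a local flow $U$.
\end{corollary}

\subsection{The Ising model at all non-critical temperatures}

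Let $\nu\ge2$ and consider
\[
H=-\beta\sum_{\{x,y\}:\,d(x,y)=1}\sigma_x\sigma_y-h\sum_x\sigma_x ,
\]
with all spins outside $\Lambda$ fixed to $+1$.
Let $\beta_c$ be the critical inverse temperature.

\begin{corollary}\label{cor:ising}
Let $h=0$ and $\beta\ge0$, $\beta\ne\beta_c$.
Then $\Omega=U(1)\,\Omega^\emptyset$ for a local flow $U$ whose constants depend only on $\nu$ and $\beta$.
\end{corollary}

For $\beta>\beta_c$ this is a statement on the line of phase coexistence, where no mixing condition that is uniform in the boundary configuration can hold.

\subsection{The three-dimensional \texorpdfstring{$\Z_2$}{Z2} gauge theory}

Put a spin $\sigma_e=\pm1$ on each lattice edge of the cube $Q=[-L,L]^3$, and fix the spins on $\partial Q$ to $+1$.
We identify the remaining edges with a set $\Lambda\subset\Z^3$ by doubling their midpoints.
Wegner's model~\cite{Wegner} is
\[
H=-\beta\sum_{p}\prod_{e\in p}\sigma_e ,
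\]
where $p$ runs over the plaquettes of $Q$.
Its low-temperature regime is the standard example of a phase without a local order parameter.
Our results show that this phase cannot be left without losing decay of correlations, whatever finite-range terms, classical or quantum, are added on the way.

\begin{corollary}\label{cor:wegner}
There is $\beta_0$ such that for every $\beta\ge\beta_0$ the following holds.
\begin{enumerate}
\item The Gibbs state of Wegner's model has decay of correlations with constants independent of $L$.
\item Fix any values of $R$, $J$ and of the constants in Definition~\ref{def:DC}.
For large $L$, no smooth path with decay of correlations joins Wegner's model to $H=0$, or to any other interaction with uniform decay of correlations.
\end{enumerate}
\end{corollary}

The proof shows that no local flow produces $\Omega$ from a product state.
So decay of correlations of a single state does not imply triviality, and uniformity is essential in Theorem~\ref{thm:trivial}.
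Obstructions to local channels in closely related models are studied in~\cite{Watanabe,XCW}.

\section{Locality estimates and the Markov property}\label{sec:tools}

\subsection{Lieb--Robinson bounds}

Let $\cexp_X$ be the normalized partial trace over $\Lambda\setminus X$.
It is a positive unital contraction, equal to the average over conjugations by unitaries supported in $\Lambda\setminus X$.
For a local generator put $k_{x,0}=\cexp_{\{x\}}K_x$ and $k_{x,j}=(\cexp_{B_j(x)}-\cexp_{B_{j-1}(x)})K_x$ for $j\ge1$.
Then
\begin{equation}\label{eq:terms}
K=\sum_{x}\sum_{j\ge0}k_{x,j},\qquad
k_{x,j}\text{ is supported in }B_j(x),\qquad
\norm{k_{x,j}}\le C\e^{-cj}.
\end{equation}
Thus $K$ is the Hamiltonian of an exponentially decaying interaction.
Let $U$ be $U(s)$ or $U(s)^*$ for a local flow.
For $A$ and $B$ supported in $X$ and $Y$, the Lieb--Robinson bound~\cite[Theorem~3.1]{NSY} gives
\begin{equation}\label{eq:LR}
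\norm{[U^*AU,B]}\le C\,\norm{A}\norm{B}\min\{\abs{X},\abs{Y}\}\,\e^{-c\,d(X,Y)} .
\end{equation}
Averaging over unitaries $B$ yields
\begin{equation}\label{eq:LR2}
\norm{U^*AU-\cexp_{\Lambda\setminus Y}(U^*AU)}\le C\,\norm{A}\min\{\abs{X},\abs{Y}\}\,\e^{-c\,d(X,Y)} .
\end{equation}
Applying this to both arguments of a covariance, we get for every unit vector $\Theta$ and $0\le2\ell\le r$
\begin{equation}\label{eq:covflow}
\Cov_{U\Theta}(X;\Lambda\setminus X_r)\le\Cov_\Theta(X_\ell;\Lambda\setminus X_{r-\ell})+C\abs{X_r}\,\e^{-c\ell}.
\end{equation}

\subsection{Quantum belief propagation}

Call $f\in L^1(\R)$ a \emph{filter} if $\int_{\abs{t}\ge T}\abs{f}\le C\e^{-cT}$ for all $T\ge0$, and put
\[
\Phi_f^H(V):=\int_\R f(t)\,\e^{-\I tH}V\e^{\I tH}\dd t .
\]
Let $H$ have finite range, $V\in\alg_{B_R(x)}$ and $r\ge R$.
By~\cite[Theorem~3.4]{NSY}, the evolutions of $V$ under $H$ and under $H_{B_r(x)}$ differ by at most $C\norm{V}\e^{C\abs{t}-cr}$.
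Splitting the integral at a small multiple of $r$ gives
\begin{equation}\label{eq:filter}
\norm{\Phi^H_f(V)-\Phi_f^{H_{B_r(x)}}(V)}\le C\norm{V}\,\e^{-cr}.
\end{equation}
In particular, $\Phi^H_f(V)$ is localized at $x$ when $\norm{V}\le J$.

We write $\Phi^H$ for $\Phi^H_f$ with the filter $f(t)=\frac4\pi\log\coth(\pi\abs{t})$, which is a probability density.
Quantum belief propagation~\cite{QBP}, in the form of~\cite[Section~4]{CMTW} at inverse temperature $1/2$, states that for every $C^1$ path of self-adjoint matrices
\begin{equation}\label{eq:QBP}
\frac{\mathrm{d}}{\mathrm{d}s}\,\e^{-H(s)/2}=-\frac14\Bigl\{\Phi^{H(s)}\bigl(\dot H(s)\bigr),\,\e^{-H(s)/2}\Bigr\}.
\end{equation}

\subsection{The global Markov property}

With $\mathsf{S}$ the von Neumann entropy, the conditional mutual information of a state $\rho$ is
\[
I_\rho(X:Y\mid Z)=\mathsf{S}(\rho_{XZ})+\mathsf{S}(\rho_{YZ})-\mathsf{S}(\rho_Z)-\mathsf{S}(\rho_{XYZ}).
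\]
In our notation, the theorem of Nishikawa and Kuwahara gives the following bound.
They report independent proofs of the global Markov property by I.~H.~Kim and by T.~H.~Yang.

\begin{theorem}[{\cite[Theorem~1]{NK}}]\label{thm:NK}
Let $\rho$ be the Gibbs state of a finite-range interaction.
Put $k=(2R+1)^\nu$ and $\kappa=2kD^k$.
For every partition $\Lambda=X\sqcup Z\sqcup Y$,
\[
I_\rho(X:Y\mid Z)\le2\kappa J\min\{\abs{X},\abs{Y}\}\exp\Bigl(-\frac{\pi\,d(X,Y)}{12\kappa(1+J)R}\Bigr).
\]
\end{theorem}

\section{Decay of correlations in the purification}\label{sec:purification}

A general operator on the doubled system is a sum of exponentially many products $\Lm(A)\Rm(B)$, so its correlations cannot be estimated term by term.
The next lemma replaces it by a single operator, of no larger norm, on the original spins in a buffer region.
Part~(c) is a vector form of the recovery bound of Junge, Renner, Sutter, Wilde and Winter~\cite{JRSWW}, and is proved by their interpolation method.

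\begin{lemma}\label{lem:isometry}
Let $\sigma$ be a faithful state on $\Hi_1\otimes\Hi_2\otimes\Hi_3$.
For $t\in\R$ and $z=\frac12+\I t$ define
\[
\cV_t\colon\hHi_{23}\to\hHi_{123},\qquad \cV_th:=\sigma_{12}^{z}\,\sigma_2^{-z}\,(\unit_1\otimes h).
\]
\begin{enumerate}
\item $\cV_t$ is an isometry.
It intertwines the actions of $\halg_3$, and of $\Rm(\alg_{23})$, on the two spaces.
\item For each $W\in\halg_1$ there is $\widetilde W\in\alg_2$ with $\norm{\widetilde W}\le\norm{W}$ and $\cV_t^*W\cV_t=\Lm(\widetilde W)$.
\item With the probability density $w(t)=\pi/(2\cosh^2\pi t)$,
\[
\int_\R w(t)\,\norm{\sigma^{z}-\cV_t\,\sigma_{23}^{z}}_2^2\dd t\le I_\sigma(1:3\mid2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T=\sigma_{12}^z\sigma_2^{-z}\in\alg_{12}$.
Then $\Tr_1(T^*T)=\sigma_2^{-\bar z}\sigma_2\sigma_2^{-z}=\unit$, so $\cV_t$ is an isometry.
It is a left multiplication by an element of $\alg_{12}$, which gives the rest of~(a).

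For $W=\Lm(A)\Rm(B)$ with $A,B\in\alg_1$, the operator $B$ commutes with $\unit_1\otimes h$.
Hence
\[
\av{\cV_th',W\cV_th}=\Tr_{23}\bigl(h'^*\,\Tr_1(T^*ATB)\,h\bigr).
\]
By linearity, $\cV_t^*W\cV_t$ has the form $\Lm(\widetilde W)$ with $\widetilde W\in\alg_2$ for all $W\in\halg_1$.
Since $\norm{\widetilde W}=\norm{\Lm(\widetilde W)}\le\norm{W}$, this proves~(b).

For~(c) consider the entire function
\[
F(z):=\Tr\bigl(\sigma^{1-z}\sigma_{12}^z\,\sigma_2^{-z}\sigma_{23}^z\bigr),
\qquad F(0)=1,\quad F'(0)=-I_\sigma(1:3\mid2).
\]
It is bounded on the strip $0\le\operatorname{Re}z\le\frac12$, so $u:=1-\operatorname{Re}F$ is the Poisson integral of its boundary values.
On the left boundary $\abs{F}\le\Tr\sigma=1$, hence $u\ge0$.
On the right boundary $F(z)=\av{\sigma^z,\cV_t\sigma_{23}^z}$ is a scalar product of unit vectors, hence $u(z)=\frac12\norm{\sigma^z-\cV_t\sigma_{23}^z}_2^2$.
Dropping the left boundary, we obtain for $0<\theta<\frac12$
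\[
u(\theta)\ge\int_\R\frac{\sin2\pi\theta}{\cosh2\pi t+\cos2\pi\theta}\;u(\tfrac12+\I t)\dd t .
\]
Divide by $\theta$ and let $\theta\to0$.
\end{proof}

\begin{proposition}\label{prop:purification}
Suppose that the Gibbs state $\rho$ of a finite-range interaction has decay of correlations, and let $m=\max\{1,2n\}$.
Then for all $X\subset\Lambda$ and $r\ge0$,
\[
\Cov_\Omega(X;\Lambda\setminus X_r)\le C\abs{X}^m\e^{-cr}.
\]
\end{proposition}

\begin{proof}
Let $\ell=r/5$ and divide $\Lambda$ into the possibly empty sets
\[
\Lambda_1=X_\ell,\qquad \Lambda_j=X_{j\ell}\setminus X_{(j-1)\ell}\quad(j=2,3,4),\qquad \Lambda_5=\Lambda\setminus X_{4\ell}.
\]
We label them by their indices.
Theorem~\ref{thm:NK} and strong subadditivity give
\[
I_\rho(1:345\mid2)\le C\abs{X_r}\e^{-c\ell},\qquad
I_\rho(5:23\mid4)\le I_\rho(5:123\mid4)\le C\abs{X_r}\e^{-c\ell}.
\]
Apply Lemma~\ref{lem:isometry} to $\rho$ with the three parts $(1,2,345)$, and to $\rho_{2345}$ with the three parts $(5,4,23)$.
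Call the isometries $\cV_t$ and $\cV_t'$.
Add the two inequalities from part~(c).
Since $w$ gives $[-1,1]$ mass at least $\frac12$, there is one $t\in[-1,1]$ at which both squared errors are at most $C\abs{X_r}\e^{-c\ell}$.
For this $t$ and $z=\frac12+\I t$, the unit vector $\Theta:=\cV_t\cV_t'\rho_{234}^z$ satisfies
\begin{equation}\label{eq:close}
\norm{\rho^z-\Theta}_2\le C\abs{X_r}^{1/2}\e^{-c\ell}.
\end{equation}

Let $W\in\halg_{\Lambda_1}$ and $W'\in\halg_{\Lambda_5}$.
By parts~(a) and~(b) of the lemma,
\[
(\cV_t\cV_t')^*\,WW'\,\cV_t\cV_t'
=(\cV_t')^*\,\Lm(\widetilde W)\,W'\,\cV_t'
=\Lm(\widetilde W\widetilde W'),
\]
where $\widetilde W\in\alg_{\Lambda_2}$ and $\widetilde W'\in\alg_{\Lambda_4}$ have no larger norms than $W$ and $W'$.
So $\av{WW'}_\Theta=\av{\widetilde W\widetilde W'}_\rho$.
The identity is mapped to the identity, and therefore
\[
\Cov_\Theta(\Lambda_1;\Lambda_5)\le\Cov_\rho(\Lambda_2;\Lambda_4)\le C\abs{X_r}^{2n}\e^{-c\ell}.
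\]
By~\eqref{eq:close}, $\Cov_{\rho^z}(\Lambda_1;\Lambda_5)\le C\abs{X_r}^m\e^{-c\ell}$ for the vector $\rho^z$.
Up to a phase, $\Omega=\exp(\I t\Lm(H))\rho^z$, and $-t\Lm(H)$ is a local generator because $\abs{t}\le1$.
The claim now follows from~\eqref{eq:covflow} and $\abs{X_r}\le\abs{X}(2r+1)^\nu$.
\end{proof}

We say that a unit vector $\Theta$ \emph{clusters at $x$} if
\begin{equation}\label{eq:cluster}
\Cov_\Theta\bigl(B_r(x);\Lambda\setminus B_{2r}(x)\bigr)\le C\e^{-cr}\qquad\text{for all }r\ge0 .
\end{equation}
Under the hypothesis of Proposition~\ref{prop:purification}, $\Omega$ clusters at every site.
By that proposition and~\eqref{eq:covflow}, so does $\rho^{1/2+\I t}$ for every $\abs{t}\le1$.

The argument of~\cite[Section~5]{CMTW} shows that local perturbations of such vectors perturb locally.

\begin{lemma}\label{lem:LPPL}
Let $\Theta$ cluster at $x$, and let $N$ be localized at $x$ with $\norm{N\Theta}=1$.
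For every $W$ supported in $\Lambda\setminus B_{2r}(x)$,
\[
\abs{\av{W}_{N\Theta}-\av{W}_\Theta}\le C\norm{W}\e^{-cr}.
\]
\end{lemma}

\begin{proof}
Let $P=(N^{(r)})^*N^{(r)}$.
Since $N^{(r)}$ commutes with $W$, we can replace $\av{N^*WN}_\Theta$ by $\av{PW}_\Theta$.
By~\eqref{eq:cluster} we can replace this by $\av{P}_\Theta\av{W}_\Theta$, and then $\av{P}_\Theta$ by $\av{N^*N}_\Theta=1$.
Each replacement costs at most $C\norm{W}\e^{-cr}$.
\end{proof}

\section{Exact local generators from decay of correlations}\label{sec:generators}

In this section $\Theta$ is a unit vector of an arbitrary lattice system on $\Lambda$ with finite-dimensional sites.
No Hamiltonian is involved.
We use the seminorm
\[
\Delta_\Theta(A):=\norm{(A-\av{A}_\Theta)\Theta}=\bigl(\av{A^*A}_\Theta-\abs{\av{A}_\Theta}^2\bigr)^{1/2}\le\norm{A\Theta}\le\norm{A}.
\]
The first lemma imitates the action of $A$ on $\Theta$ by a self-adjoint operator.
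What matters is that the \emph{operator norm} of the new operator is bounded by $\Delta_\Theta(A)$, which may be far smaller than $\norm{A}$.

\begin{lemma}\label{lem:step}
Let $X\subset X'\subset\Lambda$ and $\zeta=\Cov_\Theta(X;\Lambda\setminus X')$.
For every $A$ supported in $X$ there is a self-adjoint $G$ supported in $X'$ with
\[
\norm{G}\le\Delta_\Theta(A)\qquad\text{and}\qquad\Delta_\Theta(A-G)\le8\norm{A}\sqrt\zeta .
\]
\end{lemma}

\begin{proof}
If $\delta:=\Delta_\Theta(A)$ vanishes, take $G=0$.
Otherwise rescale so that $\norm{A}=\frac12$.
Then $W:=A-\av{A}_\Theta$ has norm at most one, and $0<\delta\le1$.
It suffices to achieve $\norm{G}\le\delta$ and $\norm{(G-W)\Theta}\le4\sqrt\zeta$.

Write $\Theta$ as a matrix $a$, with rows indexed by an orthonormal basis for $X'$ and columns by one for $\Lambda\setminus X'$.
Operators on $X'$ act on $a$ from the left, and operators on $\Lambda\setminus X'$ act by their transposes from the right.
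Put $b=Wa$, so that $\norm{b}_2=\delta$.
The covariances of $W$ and of $W^*W$ with all operators of norm one on $\Lambda\setminus X'$ are at most $\zeta$.
By duality,
\begin{equation}\label{eq:ab}
\norm{a^*b}_1\le\zeta,\qquad\norm{b^*b-\delta^2a^*a}_1\le\zeta .
\end{equation}
We use twice the inequality $\norm{\sqrt{\alpha}-\sqrt{\alpha'}}_2^2\le\norm{\alpha-\alpha'}_1$ of Powers and St{\o}rmer~\cite{PS}, valid for $\alpha,\alpha'\ge0$.

Let $a=u\abs{a}$ and $b=v\abs{b}$ be polar decompositions.
The contraction $T:=vu^*$ on $X'$ satisfies
\begin{equation}\label{eq:T}
\norm{\delta Ta-b}_2=\norm{v(\delta\abs{a}-\abs{b})}_2\le\sqrt\zeta .
\end{equation}
Next consider the density matrices $\alpha=aa^*$ and $\alpha'=bb^*/\delta^2$ on $X'$.
Their square roots are $ua^*$ and $bv^*/\delta$.
Let $P$ be the projection onto the positive spectral subspace of $\alpha-\alpha'$, and $P^\perp=\unit-P$.
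Then
\[
\Tr(P^\perp\alpha)+\Tr(P\alpha')=1-\tfrac12\norm{\alpha-\alpha'}_1\le\Tr\bigl(\sqrt\alpha\sqrt{\alpha'}\bigr)\le\norm{a^*b}_1/\delta .
\]
With~\eqref{eq:ab} and $\delta\le1$ this gives
\begin{equation}\label{eq:P}
\delta\norm{P^\perp a}_2\le\sqrt\zeta,\qquad\norm{Pb}_2\le\sqrt\zeta .
\end{equation}
Define $G:=\delta\,(P^\perp TP+PT^*P^\perp)$.
It is self-adjoint and off-diagonal with respect to $P$, so $\norm{G}\le\delta$.
Finally,
\[
Ga-b=P^\perp(\delta Ta-b)-Pb-\delta P^\perp TP^\perp a+\delta PT^*P^\perp a ,
\]
and each of the four terms has Hilbert--Schmidt norm at most $\sqrt\zeta$ by~\eqref{eq:T} and~\eqref{eq:P}.
\end{proof}

We now iterate the lemma.
For Section~\ref{sec:trivial} we need the outcome to depend locally on a parameter, so we treat families from the start.
Fix $x\in\Lambda$ and $\Gamma\subset\Lambda$, and abbreviate $B_r=B_r(x)$.
A family of operators $(A_S)_{S\subset\Gamma}$ is a \emph{localized family} if all $A_S$ are localized at $x$ with common constants, and $A_S^{(r)}$ can be chosen to depend on $S$ only through $S\cap B_r$.
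Sums, products and adjoints of localized families are localized families.

A family of unit vectors $(\Theta_S)_{S\subset\Gamma}$, with expectations $\av{\cdot}_S$ and seminorms $\Delta_S$, is \emph{admissible} if all $\Theta_S$ cluster at $x$ with common constants and
\begin{equation}\label{eq:LI}
\abs{\av{W}_S-\av{W}_{S\cap B_{2r}}}\le C\norm{W}\e^{-cr}
\qquad\text{for all $W$ supported in $B_r$.}
\end{equation}
In that case the numbers $\av{A_S}_S$ form a localized family whenever the $A_S$ do.
Indeed, they are within $C\e^{-cr}$ of $\av{A_S^{(r)}}_{S\cap B_{2r}}$.
For $\Gamma=\emptyset$ condition~\eqref{eq:LI} is empty, and we are dealing with one clustering vector and one localized operator.

\begin{proposition}[Exact local generators]\label{prop:exact}
Let $(\Theta_S)$ be admissible and let $(A_S)$ be a localized family.
Then there is a localized family of self-adjoint operators $(K_S)$ with
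\[
K_S\,\Theta_S=\bigl(A_S-\av{A_S}_S\bigr)\Theta_S\qquad\text{for all }S\subset\Gamma .
\]
\end{proposition}

\begin{proof}
Let $r_k=4^k$ for $k\ge0$.
We construct self-adjoint operators $K_{S,k}$, supported in $B_{r_k}$ and depending only on $S\cap B_{r_k}$, starting from $K_{S,0}=0$.
The remainder
\[
D_{S,k}:=A_S^{(r_k)}-K_{S,k}
\]
is then also supported in $B_{r_k}$ and depends only on $S\cap B_{r_k}$.

Given $K_{S,k}$, put $S'=S\cap B_{r_{k+1}}$.
Apply Lemma~\ref{lem:step} to the vector $\Theta_{S'}$, the operator $D_{S,k}=D_{S',k}$ and the sets $B_{r_k}\subset B_{2r_k}$, making one choice for each $S'$.
Call the result $G_{S,k}$, and set $K_{S,k+1}:=K_{S,k}+G_{S,k}$.
Then
\begin{equation}\label{eq:recursion}
D_{S,k+1}=(D_{S,k}-G_{S,k})+\bigl(A_S^{(r_{k+1})}-A_S^{(r_k)}\bigr),
\end{equation}
where the second bracket has norm at most $C\e^{-cr_k}$.
Since $\norm{G_{S,k}}\le\norm{D_{S,k}}$, we have $\norm{D_{S,k+1}}\le2\norm{D_{S,k}}+C$, and hence the crude bound
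\[
\norm{D_{S,k}}\le C2^k .
\]

Let $W=D_{S,k}-G_{S,k}$.
Lemma~\ref{lem:step} and~\eqref{eq:cluster} give $\Delta_{S'}(W)\le C2^k\e^{-cr_k}$.
The operators $W$ and $W^*W$ are supported in $B_{2r_k}$, so~\eqref{eq:LI} with $r=2r_k$ gives
\[
\abs{\Delta_S(W)^2-\Delta_{S'}(W)^2}\le C4^k\e^{-cr_k}.
\]
Together with~\eqref{eq:recursion} this yields $\Delta_S(D_{S,k+1})\le C2^k\e^{-cr_k}$.
Only the crude bound entered this estimate, so its constants do not depend on $k$.
As $r_{k+1}=4r_k$ and $2^k=\sqrt{r_k}$, we conclude that
\[
\Delta_S(D_{S,k})\le C\e^{-cr_k}\qquad\text{for all $S$ and $k$.}
\]
This holds in particular for $S'$.
The norm bound of Lemma~\ref{lem:step} therefore improves to
\[
\norm{G_{S,k}}\le\Delta_{S'}(D_{S',k})\le C\e^{-cr_k}.
\]

Consequently $K'_S:=\sum_kG_{S,k}$ converges.
It is a localized family: for $r_k\le r<r_{k+1}$ it is within $C\e^{-cr}$ of $K_{S,k}$, and for $r<1$ we approximate it by zero.
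Moreover, $\Delta_S(A_S-K'_S)=\lim_k\Delta_S(D_{S,k})=0$.
So $K_S:=K'_S-\av{K'_S}_S$ has all the required properties.
\end{proof}

\section{Automorphic equivalence from decay of correlations}\label{sec:flow}

\begin{theorem}[Automorphic equivalence of Gibbs states]\label{thm:flow}
For a smooth path of finite-range interactions the following are equivalent.
\begin{enumerate}
\item The path has decay of correlations.
\item The state $\rho(0)$ has decay of correlations, and there is a local flow $U$ on the doubled system with
\[
\Omega(s)=U(s)\,\Omega(0)\qquad\text{for all }s\in[0,1].
\]
\end{enumerate}
\end{theorem}

Condition~(a) involves only the states $\rho(s)$.
Nothing is assumed about subsystems, other boundary conditions, nearby Hamiltonians or the gap of a Gibbs sampler.

\begin{proof}
(a)$\Rightarrow$(b).
Write $\dot H(s)=\sum_xV_x(s)$ with
\begin{equation}\label{eq:Vx}
V_x(s):=\sum_{Z\ni x}\frac{\dot\Psi(s)(Z)}{\abs{Z}}\in\alg_{B_R(x)},\qquad\norm{V_x(s)}\le J .
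\end{equation}
By~\eqref{eq:filter}, the self-adjoint operator
\[
A_x(s):=-\tfrac14\,(\Lm+\Rm)\bigl(\Phi^{H(s)}(V_x(s))\bigr)
\]
on the doubled system is localized at $x$.
Since $\Omega(s)=\e^{-H(s)/2}/\norm{\e^{-H(s)/2}}_2$, equation~\eqref{eq:QBP} becomes
\[
\I\,\dot\Omega(s)=\sum_x\xi_x(s),\qquad
\xi_x(s):=\I\bigl(A_x(s)-\av{A_x(s)}_{\Omega(s)}\bigr)\Omega(s).
\]
By Proposition~\ref{prop:purification}, $\Omega(s)$ clusters at $x$.
Apply Proposition~\ref{prop:exact} with $\Gamma=\emptyset$ to the operator $\I A_x(s)$.
It gives a self-adjoint $K_x(s)$, localized at $x$ with constants $C_1,c_1$ independent of $x$ and $s$, such that
\begin{equation}\label{eq:Kx}
K_x(s)\,\Omega(s)=\xi_x(s).
\end{equation}

It remains to choose $K_x(s)$ continuously.
Fix $x$ and $s_0$, and let $\chi(s):=\xi_x(s)-K_x(s_0)\Omega(s)$.
This vector is continuous in $s$ and vanishes at $s_0$, and $\av{\Omega(s),\chi(s)}$ is real.
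Suppressing $s$, the operator
\[
E:=\ket{\chi}\bra{\Omega}+\ket{\Omega}\bra{\chi}-\av{\Omega,\chi}\,\ket{\Omega}\bra{\Omega}
\]
is thus self-adjoint and maps $\Omega$ to $\chi$.
On a neighbourhood of $s_0$ we have $\norm{E(s)}\le\e^{-c_1\diam\Lambda}$, so $E(s)$ is localized at $x$ with constants $1,c_1$.
On this neighbourhood $K_x(s_0)+E(s)$ is a continuous solution of~\eqref{eq:Kx} with constants $C_1+1,c_1$.
Equation~\eqref{eq:Kx} and these constants are preserved by convex combinations.
A partition of unity therefore gives a continuous solution on $[0,1]$ with the same constants.
Then $\I\dot\Omega(s)=\sum_xK_x(s)\Omega(s)$, which is~(b).

(b)$\Rightarrow$(a).
Use~\eqref{eq:covflow} with $\ell=r/3$, and apply Proposition~\ref{prop:purification} to $\Omega(0)$ and the set $X_\ell$.
This gives $\Cov_{\Omega(s)}(X;\Lambda\setminus X_r)\le C\abs{X}^m\e^{-cr}$.
Restrict to left multiplications and take $r=d(X,Y)-1$.
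\end{proof}

\begin{remark}
Suppose that all $H(s)$ commute with an on-site unitary representation $g\mapsto u_g$ of a compact group.
The unitaries $\psi\mapsto u_g\psi u_g^*$ then fix every $\Omega(s)$ and preserve supports.
Averaging $K(s)$ over them yields a symmetric flow with the same constants.
\end{remark}

\section{Triviality from uniform decay of correlations}\label{sec:trivial}

We now assume uniform decay of correlations, but no path.
The Gibbs state can be built by adding one site after another, as in~\cite{BK,CMTW}, but that takes $\abs{\Lambda}$ steps.
We add all sites simultaneously, and let auxiliary qubits record which sites are already present.
Attach one qubit to each site of the doubled system.
Let $\ket{S}$ be the basis vector in which the qubits in $S$ have the value~$1$ and all others have the value~$0$.

\begin{theorem}[Characterization of uniform decay of correlations]\label{thm:trivial}
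For a finite-range interaction the following are equivalent.
\begin{enumerate}
\item The interaction has uniform decay of correlations.
\item There is a local generator $\sum_xK_x$ on the doubled system with the auxiliary qubits such that
\[
\exp\Bigl(-\I\sum_{x\in S}K_x\Bigr)\,\ket{\emptyset}\otimes\Omega^\emptyset=\ket{S}\otimes\Omega^S\qquad\text{for all }S\subset\Lambda .
\]
\item For all $S\subset\Lambda$ and all disjoint non-empty $X,Y\subset\Lambda$,
\[
\norm{\rho^S_{X\cup Y}-\rho^S_X\otimes\rho^S_Y}_1\le C\abs{X}\,\e^{-c\,d(X,Y)} .
\]
\end{enumerate}
\end{theorem}

For $S=\Lambda$, statement~(b) prepares the Gibbs state exactly from a product state, by a time-independent Hamiltonian acting for unit time.
Statement~(c) is a by-product.
For general states, passing from covariances to the trace norm costs a factor exponential in $\abs{X}$.

\begin{proof}
(a)$\Rightarrow$(b).
By Proposition~\ref{prop:purification}, all $\Omega^S$ cluster at every site, with common constants.
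We write $\av{\cdot}_S$ for their expectations.

\emph{Step 1: adding one site.}
Fix $x$ and let $S\subset\Gamma:=\Lambda\setminus\{x\}$.
The operator $V=H_{S\cup\{x\}}-H_S$ lies in $\alg_{B_R(x)}$ and has norm at most $J$.
Let $\eta_S$ be the value at $s=1$ of the solution of
\[
\dot\eta(s)=-\tfrac14\,\Phi^{H_S+sV}(V)\,\eta(s),\qquad\eta(0)=\unit .
\]
Then $\norm{\eta_S^{\pm1}}\le\e^{J/4}$, and $\e^{-H_{S\cup\{x\}}/2}=\eta_S\,\e^{-H_S/2}\,\eta_S^*$ by~\eqref{eq:QBP}.
For $r\ge R$, replacing $S$ by $S\cap B_r(x)$ leaves $V$ unchanged and restricts $H_S+sV$ to $B_r(x)$.
By~\eqref{eq:filter} and Duhamel's formula,
\[
\norm{\eta_S^{\pm1}-\eta_{S\cap B_r(x)}^{\pm1}}\le C\e^{-cr},\qquad\eta_{S\cap B_r(x)}\in\alg_{B_r(x)} .
\]
So the operators $E_S:=\Lm(\eta_S)\Rm(\eta_S^*)$ and their inverses are localized families, and
\[
\Omega^{S\cup\{x\}}=N_S\,\Omega^S,\qquad N_S:=\lambda_S^{-1/2}E_S,\qquad\lambda_S:=\av{E_S^*E_S}_S\in[\e^{-J},\e^{J}].
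\]
In particular each $N_S$ is localized at $x$, with common constants.

\emph{Step 2: admissibility.}
Let $W\in\halg_{B_r(x)}$ and $d(x,y)>2r$.
Then $W$ is supported outside the ball of radius $d(x,y)/2$ around $y$.
By Step~1 for the site $y$ and Lemma~\ref{lem:LPPL}, adding $y$ to any set changes the expectation of $W$ by at most $C\norm{W}\e^{-c\,d(x,y)}$.
Adding the sites of $S\setminus B_{2r}(x)$ to $S\cap B_{2r}(x)$ one at a time and summing proves~\eqref{eq:LI}.
Thus $(\Omega^S)_{S\subset\Gamma}$ is admissible.
It follows that $(\lambda_S)$ is a localized family, so $\abs{\lambda_S-\lambda_{S\cap B_r(x)}}\le C\e^{-cr}$.
Since $\lambda\mapsto\lambda^{\pm1/2}$ is Lipschitz on $[\e^{-J},\e^J]$, also $(N_S)$ and $(N_S^{-1})$ are localized families.

\emph{Step 3: making the adjoint remove the site.}
Put $P_S=N_S^*N_S$, so that $\av{P_S}_S=1$.
Proposition~\ref{prop:exact}, applied to $(P_S)$ and to $(\I P_S)$, gives self-adjoint localized families with
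\[
K'_S\,\Omega^S=(P_S-\unit)\Omega^S,\qquad K''_S\,\Omega^S=\I(P_S-\unit)\Omega^S .
\]
Then $M_S:=\frac12(K_S'-\I K_S'')$ satisfies $M_S\Omega^S=(P_S-\unit)\Omega^S$ and $M_S^*\Omega^S=0$.
The localized family $T_S:=(N_S^*)^{-1}(\unit+M_S)$ therefore obeys
\begin{equation}\label{eq:TS}
T_S\,\Omega^S=N_S\,\Omega^S=\Omega^{S\cup\{x\}},\qquad
T_S^*\,\Omega^{S\cup\{x\}}=(\unit+M_S^*)\,\Omega^S=\Omega^S .
\end{equation}

\emph{Step 4: adding all sites.}
Define
\[
K_x:=\frac{\I\pi}{2}\sum_{S\subset\Lambda\setminus\{x\}}\Bigl(\ket{S\cup\{x\}}\bra{S}\otimes T_S-\ket{S}\bra{S\cup\{x\}}\otimes T_S^*\Bigr).
\]
This operator is self-adjoint and is a direct sum over $S$, so $\norm{K_x}\le C$.
Replacing $T_S$ by $T_S^{(r)}$ changes it by at most $C\e^{-cr}$.
The result is supported in $B_r(x)$, because $T_S^{(r)}$ depends only on $S\cap B_r(x)$.
Hence $K_x$ is localized at $x$.

The vectors $e_S:=\ket{S}\otimes\Omega^S$, $S\subset\Lambda$, are orthonormal.
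By~\eqref{eq:TS}, for $x\notin S$,
\[
K_x\,e_S=\tfrac{\I\pi}{2}\,e_{S\cup\{x\}},\qquad K_x\,e_{S\cup\{x\}}=-\tfrac{\I\pi}{2}\,e_S .
\]
So the span of the $e_S$ is invariant under all $K_x$.
If we identify it with $(\mathbb{C}^2)^{\otimes\Lambda}$, then $K_x$ acts as $\pi/2$ times the second Pauli matrix at $x$.
On this subspace the $K_x$ commute, and $\e^{-\I K_x}e_S=e_{S\cup\{x\}}$ for $x\notin S$.
This proves~(b).

\medskip
(b)$\Rightarrow$(c).
Let $K=\sum_{x\in S}K_x$ and $q=d(X,Y)$.
Obtain $K'$ by deleting from~\eqref{eq:terms} all terms $k_{x,j}$ for which $B_j(x)$ meets both $X_{q/2}$ and its complement.
The vector $\e^{-\I K'}e_\emptyset$ is a product across this cut, which separates $X$ from $Y$.
For each $j$, at most $\abs{X}(q+2j+1)^\nu$ terms are deleted, and each is at distance at least $q/2-2j$ from $X\cup Y$.
For $O$ supported in $X\cup Y$ with $\norm{O}\le1$, Duhamel's formula and~\eqref{eq:LR} give
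\begin{align*}
\norm{\e^{\I K}O\e^{-\I K}-\e^{\I K'}O\e^{-\I K'}}
&\le\sum_{\text{deleted}}\ \sup_{0\le t\le1}\norm{[k_{x,j},\e^{\I tK}O\e^{-\I tK}]}\\
&\le C\abs{X}\sum_{j\ge0}(q+2j+1)^{2\nu}\,\e^{-cj-c\max\{q/2-2j,0\}}
\le C\abs{X}\e^{-cq}.
\end{align*}
Thus $\rho^S_{X\cup Y}$ is within $C\abs{X}\e^{-cq}$ of a product state in trace norm.
It is then within three times that distance of the product of its marginals.

\medskip
(c)$\Rightarrow$(a) is H\"older's inequality.
\end{proof}

\section{Local Lindblad evolutions from decay of correlations}\label{sec:lindblad}

The last theorem concerns the original spins alone.

\begin{theorem}\label{thm:lindblad}
Consider a smooth path with decay of correlations, and let $\ell\ge1$.
There are Lindblad generators $\cL_x(s)$, piecewise constant in $s$, acting on $B_\ell(x)$ and of diamond norm at most $C$, such that the solution of
\[
\dot\omega(s)=\sum_{x}\cL_x(s)\,\omega(s),\qquad\omega(0)=\rho(0),
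\]
satisfies $\norm{\omega(s)-\rho(s)}_1\le C\abs{\Lambda}\,\e^{-c\ell}$ for all $s\in[0,1]$.
The constants do not depend on $\ell$.
\end{theorem}

The reversed path satisfies the same hypothesis, so the connection goes both ways.

\begin{proof}
Fix $s$ and $x$, and let $V=V_x(s)$ be as in~\eqref{eq:Vx}.
Let $\delta_x$ be the derivative of the Gibbs state of $H+uV$ at $u=0$, so that $\dot\rho=\sum_x\delta_x$.

Work in an eigenbasis of $H$, with energies $E_a$ and Gibbs weights $p_a$, and put $\varepsilon=E_a-E_b$.
Duhamel's formula gives
\[
(\delta_x-\av{V}_\rho\,\rho)_{ab}=-\sqrt{p_ap_b}\;\frac{\sinh(\varepsilon/2)}{\varepsilon/2}\,V_{ab}.
\]
Define self-adjoint operators $F$ and $G$ by
\[
F_{ab}=-\e^{-\varepsilon^2}\,\frac{\sinh(\varepsilon/2)}{\varepsilon/2}\,V_{ab},\qquad
G_{ab}=-\I\,\frac{1-\e^{-\varepsilon^2}}{\varepsilon}\,V_{ab}.
\]
Since $p_b-p_a=2\sqrt{p_ap_b}\,\sinh(\varepsilon/2)$ and $\av{F}_\rho=-\av{V}_\rho$,
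\[
\delta_x=-\I[G,\rho]+\rho^{1/2}(F-\av{F}_\rho)\rho^{1/2}.
\]
Both $F$ and $G$ have the form $\Phi^H_f(V)$ with a filter $f$.
For $F$, the multiplier $-\int_{-1/2}^{1/2}\e^{u\varepsilon-\varepsilon^2}\dd u$ is the Fourier transform of a function bounded by a Gaussian.
For $G$, take $f(t)=\operatorname{sgn}(t)\int_{\abs{t}}^\infty\gamma$, where $\gamma$ is the Gaussian density with Fourier transform $\e^{-\varepsilon^2}$.
So $F$ and $G$ are localized at $x$.
For a large enough constant $g$, the operator $P:=\unit+(F-\av{F}_\rho)/g$ is positive.
Then $\tau:=\rho^{1/2}P\rho^{1/2}$ is a state, and
\begin{equation}\label{eq:delta}
\delta_x=-\I[G,\rho]+g\,(\tau-\rho).
\end{equation}

We next construct a channel on $B_\ell(x)$ that nearly maps $\rho$ to $\tau$.
Let $r=\ell/3$, and let the regions $1$, $2$ and $3$ be $B_{2r}(x)$, $B_{3r}(x)\setminus B_{2r}(x)$ and the rest of $\Lambda$.
By Theorem~\ref{thm:NK} and Lemma~\ref{lem:isometry} there is $z=\frac12+\I t$ with $\abs{t}\le1$ and
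\[
\norm{\rho^z-\cV_t\rho_{23}^z}_2\le C\e^{-cr}.
\]
The operator $\rho^{-\I t}P\rho^{\I t}$ is localized at $x$, since the conjugation only translates the filter.
So is its square root $N$: use the positive approximations given by $\cexp_{B_j(x)}$ and the bound $\norm{\sqrt A-\sqrt B}\le\norm{A-B}^{1/2}$.
The vector $\Theta:=\Rm(N)\rho^z$ satisfies $\Theta\Theta^*=\tau$.
By Lemma~\ref{lem:LPPL}, the marginals of the vectors $\Theta$ and $\rho^z$ on the doubled region $23$ differ by at most $C\e^{-cr}$ in trace norm.
Uhlmann's theorem~\cite{Uhlmann} provides a unitary $U\in\halg_1$ with $\norm{U\rho^z-\Theta}_2\le C\e^{-cr}$.
Hence
\[
\norm{U\cV_t\rho_{23}^z-\Theta}_2\le C\e^{-cr}.
\]
The isometry $U\cV_t$ intertwines $\Rm(\alg_{23})$ and $\Lm(\alg_3)$.
It is therefore an isometry $\Hi_2\to\Hi_{12}\otimes\overline{\Hi_1}$, tensored with the identity on the remaining factors.
Tracing out $\overline{\Hi_1}$ defines a channel $\mathcal{N}$ from region $2$ to region $12$ with
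\[
(\mathcal{N}\otimes\mathrm{id}_3)(hh^*)=(U\cV_th)(U\cV_th)^*\qquad\text{for }h\in\hHi_{23}.
\]
Taking $h=\rho_{23}^z$, we see that the channel $\mathcal{E}:=\mathcal{N}\circ\Tr_1$ on $B_\ell(x)$ satisfies $\norm{\mathcal{E}(\rho)-\tau}_1\le C\e^{-c\ell}$.

Set
\[
\cL_x:=-\I[\cexp_{B_\ell(x)}G,\,\cdot\,]+g\,(\mathcal{E}-\mathrm{id}).
\]
By~\eqref{eq:delta}, $\norm{\cL_x\rho-\delta_x}_1\le C\e^{-c\ell}$.
By continuity, the same $\cL_x$ satisfies this bound, with $2C$ in place of $C$, on a neighbourhood of $s$.
Compactness gives a piecewise constant choice on $[0,1]$.
Lindblad evolutions contract the trace norm, so
\[
\norm{\omega(s)-\rho(s)}_1\le\int_0^s\sum_x\norm{\cL_x(s')\rho(s')-\delta_x(s')}_1\dd s'\le C\abs{\Lambda}\e^{-c\ell}.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:noexact}
In general, no Lindblad evolution of bounded local strength follows such a path exactly.
Consider the Ising model with plus boundary conditions, $\beta>\beta_c$ and spontaneous magnetization $m^*>0$, and increase $h$ from zero.
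This path has decay of correlations, as shown in Appendix~\ref{app:ising}.
Let $P$ be the indicator that all spins on the outer boundary of a box of side $r$ inside $\Lambda$ equal $-1$.
At $h=0$,
\[
\partial_h\log\av{P}=\sum_x\bigl(\av{\sigma_xP}/\av{P}-\av{\sigma_x}\bigr)\le-m^*r^\nu .
\]
Indeed, every term is non-positive by the FKG inequality.
For $x$ in the box, the conditional expectation is non-positive and $\av{\sigma_x}\ge m^*$.

On the other hand, let $\cL=\sum_Z\cL_Z$ be a sum of Lindblad generators with $\sum_{Z\ni z}\norm{\cL_Z}_\diamond\le C$ for all $z$.
Only terms that meet the support of $P$ contribute to $\Tr(P\cL\rho)$.
We have $\rho=P\rho+P^\perp\rho$ and $\Tr(P\cL_Z(P^\perp\rho))\ge0$, so $\Tr(P\cL\rho)\ge-Cr^{\nu-1}\av{P}$.
For large $r$ this rules out $\partial_h\rho=\cL\rho$.
\end{remark}

\appendix

\section{Details on Section~\ref{sec:applications}}\label{app}

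Both models are classical, so the covariance of two operators on disjoint sets equals that of their diagonal parts.
It therefore suffices to consider functions $f$ and $g$ of the spins in $X$ and in $Y$, with $\abs{f},\abs{g}\le1$.

\subsection{The Ising model}\label{app:ising}

\begin{proof}[Proof of Corollary~\ref{cor:ising}]
For real $f$ and $g$, the functions $\sum_{x\in X}\sigma_x\pm f$ and $\sum_{y\in Y}\sigma_y\pm g$ are increasing.
By the FKG inequality~\cite{FV}, the covariance of $f$ and $g$ is thus bounded in modulus by that of the two sums.
Splitting into real and imaginary parts gives
\[
\Cov_\rho(X;Y)\le4\sum_{x\in X}\sum_{y\in Y}\bigl(\av{\sigma_x\sigma_y}-\av{\sigma_x}\av{\sigma_y}\bigr).
\]
By the GHS inequality~\cite{GHS}, the truncated two-point function does not increase when non-negative fields are increased.
Fixing spins to $+1$ is a limit of this operation.
For all $h\ge0$ and all $\Lambda$, the truncated two-point function is therefore at most its value in the infinite-volume plus state at $h=0$.
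That value decays exponentially for $\beta<\beta_c$ by~\cite{ABF}.
For $\beta>\beta_c$ it does so by~\cite{CCS} if $\nu=2$ and by~\cite{DGR} if $\nu\ge3$.

Now take the polygonal path $(0,0)\to(0,h_0)\to(\beta,h_0)\to(\beta,0)$ in the plane of the two parameters, with a $C^1$ parametrization.
On the first leg the states are products.
For large $h_0$ the second leg satisfies Dobrushin's condition, which gives exponential decay of the truncated two-point function uniformly in $\Lambda$~\cite[Chapter~8]{Georgii}.
The third leg was treated above.
So Theorem~\ref{thm:flow} applies.
\end{proof}

\subsection{The gauge theory}

Write $\sigma_e=(-1)^{a(e)}$, where $a$ is a $\Z_2$-valued $1$-cochain vanishing on $\partial Q$.
Its flux $F=\mathrm{d}a$ is identified with the set of frustrated plaquettes, and $a$ has weight proportional to $\e^{-2\beta\abs{F}}$.
The cohomology of a three-dimensional box relative to its boundary vanishes in degrees $0$, $1$ and $2$.
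So $F$ ranges over all closed $2$-cochains that vanish on $\partial Q$, each with the same number of preimages.

Call two plaquettes adjacent if they lie in a common unit cube.
There is $C_0$ such that at most $C_0^k$ connected sets of $k$ plaquettes contain a given plaquette.
For a connected set $\gamma$, let $Q_\gamma\subset Q$ be the smallest box containing both unit cubes next to each plaquette of $\gamma$.
Its sides have length at most $\abs{\gamma}+1$.

Each connected component $\gamma$ of $F$ is closed and vanishes on $\partial Q_\gamma$.
For each such $\gamma$ fix a cochain $a_\gamma$, supported on the interior edges of $Q_\gamma$, with $\mathrm{d}a_\gamma=\gamma$.
Then
\begin{equation}\label{eq:gauge}
a=a_F+\mathrm{d}\phi,\qquad a_F:=\sum_{\gamma\text{ component of }F}a_\gamma ,
\end{equation}
for a unique $\Z_2$-valued function $\phi$ on the vertices that vanishes on $\partial Q$.
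Deleting a component from $F$ shows that a given $\gamma$ occurs as a component with probability at most $\e^{-2\beta\abs{\gamma}}$.
We choose $\beta_0$ with $3C_0\e^{-2\beta_0}\le\frac12$.

\begin{proof}[Proof of Corollary~\ref{cor:wegner}\,(a)]
We use a swapping argument, as in~\cite{AC}.
We may assume that no edge of $X$ shares a vertex with an edge of $Y$.
Averaging over gauge transformations then acts independently on $f$ and $g$, so we may take both to be gauge invariant.
By~\eqref{eq:gauge}, $f$ is then a function of those components $\gamma$ of $F$ for which $Q_\gamma$ contains an edge of $X$.
The same holds for $g$ and $Y$.

Let $F'$ be an independent copy of $F$, and call the components $\Gamma$ of $F\cup F'$ clusters.
The covariance is the expectation of $(f(F)-f(F'))\,g(F)$.
Exchange $F$ and $F'$ on all clusters for which $Q_\Gamma$ contains an edge of $X$.
This is a measure preserving involution that fixes $F\cup F'$.
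It changes the sign of $(f(F)-f(F'))\,g(F)$, unless some $Q_\Gamma$ contains edges of both $X$ and $Y$.

A given $\Gamma$ is a cluster with probability at most $(3\e^{-2\beta})^{\abs{\Gamma}}$.
Indeed, there are at most $3^{\abs{\Gamma}}$ choices of $(F\cap\Gamma,F'\cap\Gamma)$, and both sets can be deleted.
If $Q_\Gamma$ contains edges of $X$ and $Y$, then $k=\abs{\Gamma}\ge c\,d(X,Y)$ and $\Gamma$ lies within distance $Ck$ of $X$.
Hence
\[
\Cov_\rho(X;Y)\le C\abs{X}\sum_{k\ge c\,d(X,Y)}k^3\,2^{-k}\le C\abs{X}\e^{-c\,d(X,Y)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wegner}\,(b)]
Suppose that such a path exists.
Concatenating the flows of Theorems~\ref{thm:trivial} and~\ref{thm:flow} gives
\[
\ket{\Lambda}\otimes\Omega=U\Theta_0 ,
\]
where $\Theta_0$ is a product vector and $U$ comes from a local flow with constants independent of $L$.
We rule this out with a string and a membrane operator, in the spirit of~\cite{BHV,Haah}.
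Below, distances are measured in the maximum norm between midpoints of edges, which is equivalent to $d$.
We take $L$ large and put $\ell=L/10$.

Let $Z:=(-1)^{\phi(0)}$, with $\phi$ from~\eqref{eq:gauge}; this is a diagonal unitary.
Let $\Sigma$ be the set of edges with exactly one endpoint in $[-L/2,L/2]^3$, and let $M$ flip all spins in $\Sigma$.
This gauge transformation preserves $F$ and changes $\phi(0)$.
So $\widehat M:=\Lm(M)\Rm(M)\in\halg_\Sigma$ satisfies
\begin{equation}\label{eq:charge}
\widehat M\,\Omega=\Omega,\qquad\widehat M(Z\Omega)=-Z\Omega .
\end{equation}

Let $\pi_\pm$ be the straight path from $0$ to $(\pm L,0,0)$.
For either sign, $\phi(0)=\sum_{e\in\pi_\pm}(a(e)+a_F(e))$.
Define unitaries $Z_\pm$ like $Z$ through this formula, but keep in $a_F$ only the components with $\abs{\gamma}\le\ell$.
Whether $\gamma$ is a component of $F$ is decided by the spins in $Q_\gamma$.
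Hence $Z_\pm$ is supported within distance $\ell+1$ of $\pi_\pm$.
Moreover,
\[
\norm{(Z-Z_\pm)\Omega}_2^2\le4\operatorname{Prob}(\text{some component has more than $\ell$ plaquettes})\le C\e^{-cL}.
\]

Let $\Sigma'$ be the set of sites within distance $\ell$ of $\Sigma$.
Each $y\in\Sigma'$ has distance at least $L/2-\ell-1>2\ell+1$ from one of the two paths.
Every operator supported within distance $\ell$ of $y$ therefore commutes with $\Lm(Z_+)$ or with $\Lm(Z_-)$.
If its norm is at most one, its expectations in $\ket{\Lambda}\otimes\Omega$ and in $\ket{\Lambda}\otimes Z\Omega$ differ by at most $C\e^{-cL}$.

Put $\Theta_1:=U^*(\ket{\Lambda}\otimes Z\Omega)$.
Let $q_y$ be the projection at $y$ onto the orthogonal complement of the local factor of $\Theta_0$.
By~\eqref{eq:LR2}, $Uq_yU^*$ is within $C\e^{-cL}$ of an operator supported within distance $\ell$ of $y$.
Its expectation in $\ket{\Lambda}\otimes\Omega$ vanishes, so $\av{q_y}_{\Theta_1}\le C\e^{-cL}$ for all $y\in\Sigma'$.
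Summing over $y$ shows that $\prod_{y\in\Sigma'}(\unit-q_y)$ has expectation at least $1-C\e^{-cL}$ in $\Theta_1$.
Hence the marginals of $\Theta_0$ and $\Theta_1$ on $\Sigma'$ differ by at most $C\e^{-cL}$ in trace norm.

By~\eqref{eq:LR2} again, $U^*\widehat MU$ is within $C\e^{-cL}$ of an operator of norm at most one supported in $\Sigma'$.
By~\eqref{eq:charge}, its expectations in $\Theta_0$ and $\Theta_1$ are $1$ and $-1$.
Thus $2\le C\e^{-cL}$, which is false for large $L$.
\end{proof}

\end{document}
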